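\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\CG}{\mathcal G}
\newcommand{\CA}{\mathcal A}
\newcommand{\CR}{\mathcal R}
\newcommand{\CW}{\mathcal W}
\newcommand{\SL}{\mathrm{SL}_2(\Z)}

\title{Cap discrepancy for quaternary quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the representations of an integer $n$ by a positive definite quaternary quadratic form which lie in a given half-space. Kloosterman's method and Deligne's theorem both stop at the error term $O(n^{3/4+\eps})$. For $n$ coprime to twice the discriminant we obtain $O(n^{7/10+\eps})$ for every form, uniformly over all half-spaces, and $O(n^{2/3+\eps})$ under a weak Diophantine condition on the direction. For sums of four squares we obtain the uniform exponent $25/36$, and $2/3$ on the Lindel\"of hypothesis for quadratic characters.
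\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a positive definite quadratic form in four variables with integer coefficients, and let $\Delta_F$ be the determinant of its Hessian. We identify $\Z^4$ with a lattice $\Lambda$ in Euclidean space $\R^4$ in such a way that $F(x)=|x|^2/2$. The $r_F(n)$ solutions of $F(x)=n$ then lie on a sphere, and half-spaces meet this sphere in caps. For a unit vector $\xi$, write $\alpha_\xi(x)\in[0,\pi]$ for the angle between $x$ and $\xi$, and put
\[
D_F(n;\xi):=\sup_{0\le r\le\pi}\Big|\#\{x\in\Lambda:F(x)=n,\ \alpha_\xi(x)\le r\}-r_F(n)\,\frac2\pi\int_0^r\sin^2\alpha\dd\alpha\Big|.
\]
The trivial bound is $D_F(n;\xi)\le r_F(n)\ll n^{1+\eps}$.

Power savings go back to Pommerenke \cite{Pom} and Malyshev \cite{Mal}. The two standard approaches both lead to $n^{3/4+\eps}$. One expands the cap in spherical harmonics and applies Deligne's theorem to each degree. The other is Kloosterman's circle method with Weil's bound, by which Magyar \cite{Mag} treated sums of squares and Diophantine directions $\xi$. For four squares and zones symmetric about a coordinate hyperplane the count is a sum of class numbers, and there Fomenko \cite{Fom} reached the exponent $1487/2000$. We know of no earlier improvement on $3/4$ which applies to all caps, or to a prescribed irrational direction. In this article we obtain both.

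\subsection{Caps on an arbitrary ellipsoid}

\begin{theorem}\label{thm:general}
Assume $\gcd(n,2\Delta_F)=1$. Then, uniformly in $\xi$,
\[
D_F(n;\xi)\ll_{F,\eps}n^{7/10+\eps}.
\]
\end{theorem}

The worst directions for our argument are those very close to a rational one. Away from these we can do better.

\begin{theorem}\label{thm:dioph}
Assume $\gcd(n,2\Delta_F)=1$, and that for some $c>0$
\begin{equation}\label{eq:dioph}
\operatorname{dist}(x,\R\xi)\ge c|x|^{-5}\quad\text{for all }x\in\Lambda\setminus\{0\}.
\end{equation}
Then $D_F(n;\xi)\ll_{F,c,\eps}n^{2/3+\eps}$.
\end{theorem}

Condition \eqref{eq:dioph} holds for almost all $\xi$. By Roth's theorem it also holds whenever $\R\xi$ is an algebraic, but not a rational, line with respect to a basis of $\Lambda$.

\subsection{Sums of four squares}

Let $0\le\theta\le1/4$ be such that, for some $A>0$ and every primitive quadratic character $\chi$ of conductor $q$,
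\begin{equation}\label{eq:subconvex}
L(s,\chi)\ll_\eps|s|^Aq^{\theta+\eps}\qquad(\Re s\ge1/2).
\end{equation}
By Conrey and Iwaniec \cite{CI}, and Petrow and Young \cite{PY} for general conductors, one may take $\theta=1/6$.

\begin{theorem}\label{thm:squares}
Let $F$ be the sum of four squares and let $n$ be odd. Then, uniformly in $\xi$,
\[
D_F(n;\xi)\ll_\eps n^{2/3+\theta/6+\eps}.
\]
In particular $D_F(n;\xi)\ll_\eps n^{25/36+\eps}$.
\end{theorem}

Since $r_F(n)\ge8n$ here, the spherical cap discrepancy of these points on $S^3$ is $O(n^{-11/36+\eps})$, in place of $O(n^{-1/4+\eps})$.

\begin{remarks}\hfill
\begin{enumerate}
\item The Lindel\"of hypothesis allows $\theta=0$, which gives the exponent $2/3$ for all caps. It follows from the Riemann hypothesis for Dirichlet $L$-functions, of which a proof has been announced in \cite{Alp}. We do not rely on this.
\item We do not determine the true exponent. If $\R\xi$ is rational then $x\cdot\xi$ takes only $O_\xi(n^{1/2})$ values, so that $D_F(n;\xi)\gg_\xi r_F(n)n^{-1/2}$. One expects the exponent $1/2$ to be correct, and this remains open.
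\end{enumerate}
\end{remarks}

\subsection{Methods and further comments}

The Weyl sums of degree $k\asymp K$ for a cap are Fourier coefficients of theta series of weight $k+2$. We assemble all of these series into one non-holomorphic theta function of weight about $K^2$, as in the Taylor expansion of a Jacobi form \cite[\S3]{EZ}. At every cusp this function is concentrated on the dual vectors in a tube of length $K$ and radius $1$ about $\R\xi$. The same tube appears in the $\delta$-method for small caps \cite{BKS,Sar}. Its vectors make a small contribution in $L^2$, with the possible exception of the multiples of a single short vector. We treat the first few multiples by Weil's bound, and everything else by Deligne's theorem. Bounding a theta series through its Petersson norm is a familiar idea, see Blomer \cite{Blo}, and Khayutin, Nelson and Steiner \cite{KNS} estimate such norms by the geometry of numbers.

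For four squares the exceptional multiples can be identified without being computed. Their contribution is the same for a whole family of centres $\xi$, and the average of the counting problem over this family is a sum of class numbers. A comparison of counting problems related by a symmetry is used to determine an exceptional term by Huang, Schindler and Shute \cite{HSS}, in the setting of the quadric cone. We estimate the class number sum by the method of Soundararajan and Young \cite{SY}. The exponents $7/10$ and $25/36$ also occur in the prime geodesic theorem \cite{LS,SY}, where estimates of the same shape are balanced.

\subsection{Notation and conventions}

We write $\e(t):=e^{2\pi it}$, and $\tau$ for the divisor function. Implied constants may depend on $F$ and $\eps$ but not on $\xi$, and $\eps$ may change from line to line. We always assume $\gcd(n,2\Delta_F)=1$. The dual lattice of $\Lambda$ is $\Lambda^*$, and $x_\perp:=x-(x\cdot\xi)\xi$. The notation $k\sim K$ means that $k$ is \emph{even} and $K\le k\le2K$, where $K\ge1$. The Chebyshev polynomials $U_k(\cos\alpha)=\sin((k+1)\alpha)/\sin\alpha$ are orthonormal for the measure $\frac2\pi\sin^2\alpha\dd\alpha$ on $[0,\pi]$.

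\section{Set-up}

\subsection{Smoothing and Weyl sums}

Define
\[
W_k(\xi):=\sum_{\substack{x\in\Lambda\\F(x)=n}}U_k(\cos\alpha_\xi(x)),\qquad
\Sigma(K;\xi):=\sup_{w,r}\Big|\frac1K\sum_kw\Big(\frac kK\Big)e^{ikr}W_k(\xi)\Big|.
\]
Here $r$ runs over $\R$, and $w$ over the $C^2$ functions supported in $[1,2]$ with $|w|,|w'|,|w''|\le1$. We call such $w$ \emph{admissible}. Note that $W_k(\xi)=0$ for odd $k$.

\begin{lemma}\label{le:smooth}
For $1\le M\le n$ we have
\[
D_F(n;\xi)\ll n^\eps\Big(\frac nM+\sup_{1\le K\le M}\Sigma(K;\xi)\Big).
\]
\end{lemma}

\begin{proof}
Put $\delta=n^\eps/M$. We may assume $\delta\le1$. Fix a smooth even $\eta\ge0$, supported in $[-1,1]$ and of integral $1$, and let $\hat\eta(s)=\int\eta(t)e^{-ist}\dd t$. For $0\le r\le\pi$ let $f_r$ be the convolution of $\delta^{-1}\eta(\cdot/\delta)$ with the indicator of $[-r,r]+2\pi\Z$. On $[0,\pi]$ the indicator of $[0,r]$ lies between $f_{\max(r-\delta,0)}$ and $f_{\min(r+\delta,\pi)}$, whose means differ by $O(\delta)$. Up to an error $O(\delta r_F(n))$ it therefore suffices to count with the weights $f_r$.

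From the Fourier series of $f_r$ and the identity $2\cos j\alpha=(U_j-U_{j-2})(\cos\alpha)$ we get $f_r(\alpha)=\sum_{k\ge0}a_kU_k(\cos\alpha)$. Here $a_0$ is the mean of $f_r$, and
\[
a_k=\frac{\sin kr}{\pi k}\hat\eta(\delta k)-\frac{\sin(k+2)r}{\pi(k+2)}\hat\eta(\delta(k+2))\qquad(k\ge1).
\]
Split $\sum_{k\ge2}a_kW_k(\xi)$ by a smooth partition of unity with supports $[K,2K]$, where $K=2^{i/2}$ and $i\ge0$. Since $\hat\eta$ is a Schwartz function, each piece is $O(\Sigma(K;\xi))$. Since also $|W_k(\xi)|\le(k+1)r_F(n)$, the pieces with $K>M$ contribute $O(1)$ in total.
\end{proof}

\subsection{Poincar\'e series}

Let $N$ be the least common multiple of $4$ and the level of $F$, and let $\Gamma=\Gamma_1(N)$. Then $\gcd(n,N)=1$. We write $z=u+iy$, and use the unitary slash operator and the inner product
\[
(f|_\kappa\gamma)(z)=\Big(\frac{|cz+d|}{cz+d}\Big)^\kappa f(\gamma z),\qquad
\langle f,g\rangle=\int_{\Gamma\backslash\mathbb H}f\bar g\,\frac{\dd u\dd y}{y^2}.
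\]
The norm is denoted by $\|\cdot\|_2$. For even $k\ge2$ let $\mathcal S_k$ consist of the functions $y^{(k+2)/2}f(z)$, with $f$ a holomorphic cusp form of weight $k+2$ for $\Gamma$. Put
\[
\CW_{k,\nu}(z):=\Big(\frac{(4\pi\nu)^{k+1}}{k!}\Big)^{1/2}y^{(k+2)/2}\e(\nu z),
\qquad\text{so that}\quad\int_0^\infty|\CW_{k,\nu}|^2\frac{\dd y}{y^2}=1.
\]
For $f\in\mathcal S_k$ and $\sigma\in\SL$ we write $f|\sigma=\sum_\nu\rho^\sigma_f(\nu)\CW_{k,\nu}$, with $\nu\in N^{-1}\Z_{>0}$. We omit $\sigma$ when it is the identity.

Let $\Gamma_\infty$ be the group of integer translations, and let
\[
G_k:=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\CW_{k,n}|\gamma\in\mathcal S_k .
\]
Unfolding gives $\langle f,G_k\rangle=\rho_f(n)$. If $(c_0,d_0)$ is the bottom row of $\sigma$, then $\Gamma_\infty\backslash\Gamma\sigma$ is parametrised by the coprime pairs $(c,d)\equiv(c_0,d_0)\bmod N$. The usual application of Poisson summation \cite[\S3.2]{Iwa} yields
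\begin{equation}\label{eq:petersson}
\rho^\sigma_{G_k}(\nu)=\delta_\sigma1_{\nu=n}+\frac{2\pi i^{-k-2}}N\sum_{c\ge1}\frac{S_\sigma(\nu,n;c)}c\,J_{k+1}\Big(\frac{4\pi\sqrt{n\nu}}c\Big),
\end{equation}
where $\delta_\sigma\in\{0,1\}$ and
\[
S_\sigma(\nu,n;c):=\sum_{\substack{d\bmod cN,\ \gcd(c,d)=1\\(c,d)\equiv\pm(c_0,d_0)\bmod N}}\e\Big(\frac{n\bar d+\nu d}c\Big).
\]
Detecting the congruence on $d$ by additive characters expresses this as a combination, with bounded coefficients, of the Kloosterman sums $S(\nu+hc/N,n;c)$ with $0\le h<N$ and $\nu+hc/N\in\Z$. Weil's bound thus gives
\begin{equation}\label{eq:weil}
S_\sigma(\nu,n;c)\ll\tau(c)\gcd(n,c)^{1/2}c^{1/2}.
\end{equation}

\begin{lemma}\label{le:deligne}
Uniformly in even $k\ge2$ we have $\|G_k\|_2\ll\tau(n)$.
\end{lemma}

\begin{proof}
Take an orthonormal basis of $\mathcal S_k$ consisting of eigenforms of the Hecke operators of index coprime to $N$. By Deligne's theorem \cite{Del}, each of its members satisfies $|\rho_f(n)|\le\tau(n)|\rho_f(1)|$. Hence
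\[
\|G_k\|_2^2=\sum_f|\rho_f(n)|^2\le\tau(n)^2\sum_f|\rho_f(1)|^2.
\]
The last sum is the right side of \eqref{eq:petersson} with $\nu=n=1$ and $\sigma=1$. It is $O(1)$ because $|J_m(x)|\le(x/2)^m/m!$.
\end{proof}

The other coefficients of $G_k$ are small on average over $k$.

\begin{lemma}\label{le:meansquare}
For $\sigma\in\SL$ and $0<\nu<n$ we have
\[
\sum_{k\sim K}|\rho^\sigma_{G_k}(\nu)|^2\ll n^\eps\Big(1+\frac{\sqrt{n\nu}}{K^2}\Big).
\]
\end{lemma}

\begin{proof}
Put $X=4\pi\sqrt{n\nu}$. By \eqref{eq:petersson} and duality it suffices to show that
\begin{equation}\label{eq:dual}
\sum_{c\ge1}\frac{|S_\sigma(\nu,n;c)|}c\,|B(X/c)|\ll n^\eps\Big(1+\frac X{K^2}\Big)^{1/2}
\end{equation}
whenever $B=\sum_{k\sim K}b_kJ_{k+1}$ and $\sum|b_k|^2=1$.

For $x\le K/3$ the bound $|J_m(x)|\le(ex/2m)^m$ gives $B(x)\ll K^{1/2}2^{-K}(x/K)^2$. By \eqref{eq:weil}, the terms with $c\ge3X/K$ are therefore acceptable.

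For positive integers $m\equiv m'\bmod2$ one has the classical relation
\[
\int_0^\infty J_m(x)J_{m'}(x)\frac{\dd x}x=\frac{1_{m=m'}}{2m}.
\]
Put $E=|B|^2+|B'|^2$ and $B_2=\sum_k(k+1)^2b_kJ_{k+1}$. As $2J_m'=J_{m-1}-J_{m+1}$, we obtain
\[
\int_0^\infty E(x)\frac{\dd x}x\ll K^{-1},\qquad\int_0^\infty|B_2(x)|^2\frac{\dd x}x\ll K^3.
\]
Bessel's equation reads $B''+B=B_2/x^2-B'/x$, whence
\[
|E'|\le2|B'||B_2|x^{-2}+2|B'|^2x^{-1}.
\]
By Cauchy--Schwarz, $E$ has total variation $O(1)$ on $[K/3,\infty)$. So for $C\le3X/K$,
\[
\sum_{c\le C}|B(X/c)|^2\le\int_0^CE(X/t)\dd t+O(1)\le C\int_0^\infty E(x)\frac{\dd x}x+O(1)\ll1+\frac X{K^2}.
\]
On the other hand \eqref{eq:weil} gives $\sum_{C/2<c\le C}|S_\sigma(\nu,n;c)|^2c^{-2}\ll n^\eps$. Applying Cauchy--Schwarz in each dyadic range proves \eqref{eq:dual}.
\end{proof}

\subsection{A theta function of large weight}

Given $K\ge1$, let $\kappa$ be the even integer with $4K^2\le\kappa<4K^2+2$. Let $h$ be the Hermite function of degree $\kappa$ on $\R$, that is, a real polynomial times $e^{-\pi t^2}$ of norm $1$ in $L^2(\R)$, with
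\begin{equation}\label{eq:ode}
h''=-4\pi^2(t_0^2-t^2)h,\qquad\pi t_0^2=\kappa+\tfrac12.
\end{equation}
We take its leading coefficient positive, and define
\[
\Phi_\xi(x):=2^{3/4}h(x\cdot\xi)e^{-\pi|x_\perp|^2},\qquad
\Theta_\xi(z):=y\sum_{x\in\Lambda}\Phi_\xi(\sqrt y\,x)\,\e(u|x|^2/2).
\]

\begin{proposition}\label{prop:theta}
The function $\Theta_\xi$ has weight $\kappa+2$ for $\Gamma$, and for $\sigma\in\SL$,
\begin{equation}\label{eq:cusp}
(\Theta_\xi|\sigma)(z)=y\sum_{x\in\Lambda^*}\epsilon_\sigma(x)\Phi_\xi(\sqrt y\,x)\,\e(u|x|^2/2).
\end{equation}
Here $\epsilon_\sigma$ is a function on $\Lambda^*/\Lambda$ which is bounded by $1$, independent of $\xi$, and invariant under the isometries of $\Lambda$.

Moreover, given complex numbers $\eta_k$ with $|\eta_k|\le1$ for $k\sim K$, there is a function $\CG$ of weight $\kappa+2$, exponentially decreasing at the cusps, with the following properties.
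\begin{enumerate}
\item For every $\xi$ we have $\displaystyle\langle\Theta_\xi,\CG\rangle=\sum_{k\sim K}\frac{\eta_kW_k(\xi)}{\sqrt{\pi n(k+1)}}$.
\item We have $\|\CG\|_2\ll Kn^\eps$.
\item For each $\sigma$ we have $\CG|\sigma=\sum_{\nu>0}g^\sigma_\nu(y)\e(\nu u)$, and for $\nu<n$,
\[
\int_0^\infty|g^\sigma_\nu(y)|^2\frac{\dd y}{y^2}\ll Kn^\eps\Big(1+\frac{\sqrt{n\nu}}{K^2}\Big).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Give the polynomials in four variables the inner product for which the monomials $x^{\mathbf a}$ are orthogonal, of squared norm $\mathbf a!$. Let $a_i^*=\sqrt\pi x_i-\frac1{2\sqrt\pi}\partial_i$. The map $p\mapsto\phi_p:=2p(a^*)e^{-\pi|x|^2}$ is a rotation-equivariant isometry into $L^2(\R^4)$. It sends $(x\cdot\xi)^\kappa/\sqrt{\kappa!}$ to $\Phi_\xi$, and a harmonic form $p$ to a positive multiple of $p(x)e^{-\pi|x|^2}$.

Consider the Maass raising operator $R_m=iy\partial_u+y\partial_y+m/2$. It takes weight $m$ to weight $m+2$ and commutes with the slash operators. If $p$ is homogeneous of degree $d$, then
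\begin{equation}\label{eq:raise}
R_{d+2}\big(y\phi_p(\sqrt y\,x)\e(u|x|^2/2)\big)=-\tfrac12\,y\,\phi_{|x|^2p}(\sqrt y\,x)\e(u|x|^2/2).
\end{equation}
Indeed, the left side applies $-\pi|x|^2+1+\frac12x\cdot\nabla+\frac12(d+2)$ to $\phi_p$. This operator agrees with $-\frac12\sum_i(a_i^*)^2$ on $\phi_p$, because $(\pi|x|^2-\frac1{4\pi}\nabla^2)\phi_p=(d+2)\phi_p$.

Let $P_k(x)=|x|^kU_k(\cos\alpha_\xi(x))$, a harmonic form of degree $k$. The expansion of $t^\kappa$ in the $U_k$ gives the orthogonal decomposition
\[
(x\cdot\xi)^\kappa=\sum_{\substack{0\le k\le\kappa\\k\text{ even}}}c_k|x|^{2j}P_k(x),\qquad
j=\frac{\kappa-k}2,\quad c_k=\frac{2(k+1)}{\kappa+k+2}\,2^{-\kappa}\binom\kappa j .
\]
The inner product of a form $p$ of degree $\kappa$ with $(x\cdot\xi)^\kappa$ is $\kappa!\,p(\xi)$. Hence the $k$th component of $\Phi_\xi$ has squared norm $\mu_k:=(k+1)c_k$. By Stirling's formula,
\begin{equation}\label{eq:mu}
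\mu_k\asymp K^{-1}\qquad(k\sim K).
\end{equation}
Multiplication by $|x|^2$ is adjoint to $\nabla^2$, so multiplying $P_k$ by $|x|^{2j}$ multiplies its squared norm by $4^j\gamma_k$, where $\gamma_k=j!\,(k+2)(k+3)\cdots(k+j+1)$. Also $P_ke^{-\pi|x|^2}$ has squared norm $(k+1)!/(4(2\pi)^k)$. It now follows from \eqref{eq:raise} that
\begin{equation}\label{eq:decomp}
\Theta_\xi=\sum_k\mu_k^{1/2}\,\CR_k\vartheta_k,
\end{equation}
where $\CR_k:=(-1)^j\gamma_k^{-1/2}R_\kappa\cdots R_{k+4}R_{k+2}$ and
\[
\vartheta_k(z):=\frac{2(2\pi)^{k/2}}{\sqrt{(k+1)!}}\,y^{(k+2)/2}\sum_{x\in\Lambda}P_k(x)\,\e(z|x|^2/2).
\]

The $\vartheta_k$ are classical theta series. They have weight $k+2$ for $\Gamma$, and lie in $\mathcal S_k$ for $k\ge2$ \cite[Chapter 10]{Iwa}. The corresponding series over the cosets in $\Lambda^*/\Lambda$ transform under $\SL$ by the Weil representation \cite[Theorem 4.1]{Bor}. This representation is unitary, does not depend on $P_k$, and commutes with the isometries of $\Lambda$. Together with \eqref{eq:raise} and \eqref{eq:decomp} this proves \eqref{eq:cusp}. Comparing normalisations, we also find
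\begin{equation}\label{eq:coefficient}
\langle\vartheta_k,G_k\rangle=\rho_{\vartheta_k}(n)=\frac{W_k(\xi)}{\sqrt{\pi n(k+1)}}.
\end{equation}

Finally we use the standard facts that the raising operator is adjoint, up to sign, to the lowering operator, and that the latter annihilates $y^{(k+2)/2}f(z)$ for holomorphic $f$; see \cite[\S4]{DFI}. The $i$th raising of such a function multiplies its squared norm by $i(k+1+i)$. Thus $\CR_k$ is an isometry on $\mathcal S_k$, and its image is orthogonal to $\CR_{k'}\mathcal S_{k'}$ for $k'\ne k$ and to $\CR_0\vartheta_0$. The same integration by parts, now over $0<y<\infty$, shows that for fixed $\nu$ the functions $\CR_k\CW_{k,\nu}$ with $k\ge2$ are orthonormal for $\mathrm dy/y^2$. We take
\[
\CG:=\sum_{k\sim K}\bar\eta_k\,\mu_k^{-1/2}\,\CR_kG_k .
\]
Then (1) follows from \eqref{eq:decomp} and \eqref{eq:coefficient}. Moreover
\[
\|\CG\|_2^2\le\sum_{k\sim K}\mu_k^{-1}\|G_k\|_2^2,\qquad
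\int_0^\infty|g^\sigma_\nu|^2\frac{\dd y}{y^2}\le\sum_{k\sim K}\mu_k^{-1}|\rho^\sigma_{G_k}(\nu)|^2 .
\]
So (2) and (3) follow from \eqref{eq:mu} and Lemmas \ref{le:deligne} and \ref{le:meansquare}.
\end{proof}

\section{Counting points on an arbitrary ellipsoid}

We measure the dual vectors by the norm
\[
\|x\|:=\big((x\cdot\xi)^2+K^2|x_\perp|^2\big)^{1/2},
\]
which satisfies $|x|\le\|x\|\le K|x|$. Let $v$ be a shortest non-zero vector of $\Lambda^*$ for this norm, and put $\lambda:=\|v\|\gg1$. Theorems \ref{thm:general} and \ref{thm:dioph} will be deduced from the following estimate.

\begin{theorem}\label{thm:weyl}
For $1\le K\le n^{1/3}$ we have
\[
\Sigma(K;\xi)\le\frac1K\sum_{k\sim K}|W_k(\xi)|\ll n^{1/2+\eps}\Big(K^{1/2}+K^{1/4}n^{1/8}\lambda^{-3/4}\Big).
\]
\end{theorem}

\subsection{Lattice points in a tube}

For $x\in\R^4$ and an interval $Y\subseteq[1/2,\infty)$ put
\[
I_Y(x):=\int_Yh(\sqrt y\,x\cdot\xi)^2e^{-\pi y|x_\perp|^2}\dd y,\qquad I(x):=I_{[1/2,\infty)}(x).
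\]
For $\CA\subseteq\Lambda^*$ let $\Theta^\sigma_\CA$ denote the part of \eqref{eq:cusp} with $x\in\CA$. It has period $N$ in $u$.

\begin{lemma}\label{le:parseval}
We have $\displaystyle\int_Y\int_0^N|\Theta^\sigma_\CA|^2\frac{\dd u\dd y}{y^2}\ll\sum_{x\in\CA}I_Y(x)$.
\end{lemma}

\begin{proof}
By Parseval's identity only vectors of equal length interact. A vector with $|x|=r$ and $|x_\perp|\le s$ lies within $\sqrt2s$ of $\pm r\xi$, so $\Lambda^*$ contains $O((1+s)^4)$ such vectors. Hence $\sum_{|x|=r}e^{-\pi y|x_\perp|^2}\ll1$, uniformly in $r$ and $y\ge1/2$. It remains to apply Cauchy--Schwarz to the vectors of each length.
\end{proof}

\begin{lemma}\label{le:integral}
We have $I_{[1/2,1]}(x)\ll K^{-1}$ for all $x$, and
\[
I(x)\ll\frac K{\|x\|^2}\Big(1+\frac{\|x\|}K\Big)^{-3}\qquad(x\ne0).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:ode}, the function $h'^2+4\pi^2(t_0^2-t^2)h^2$ is non-increasing for $t\ge0$. We have $h'(0)=0$ and $h(0)^2=2^{1/2-\kappa}\binom\kappa{\kappa/2}\ll K^{-1}$. So $h(t)^2\ll K^{-1}$ for $|t|\le t_0/2$. Since $t_0\asymp K$ and $h$ has norm $1$, it follows that
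\begin{equation}\label{eq:h1}
\int_0^Sh(as)^2\dd s\ll S/K\qquad(a\in\R,\ S>0).
\end{equation}
This proves the first assertion. Multiplication by $2\sqrt\pi t$ is the sum of the creation and annihilation operators, so we also have
\begin{equation}\label{eq:h2}
\int_\R t^4h(t)^2\dd t\ll K^4,\qquad\int_\R|t|h(t)^2\dd t\ll K.
\end{equation}

Put $a=|x\cdot\xi|$ and $b=|x_\perp|$. If $a\ge Kb$, then $\|x\|\asymp a$, and \eqref{eq:h2} gives
\[
I(x)\le2a^{-2}\int_{a/2}^\infty t\,h(t)^2\dd t\ll a^{-2}\min(K,K^4a^{-3}).
\]
If $a<Kb$, then $\|x\|\asymp Kb$. Splitting into dyadic ranges $S\le\sqrt y\le2S$, with $S\ge1/2$, and using \eqref{eq:h1}, we get
\[
I(x)\ll K^{-1}\sum_SS^2e^{-\pi S^2b^2}\ll K^{-1}b^{-2}(1+b)^{-3}.\qedhere
\]
\end{proof}

\begin{lemma}\label{le:tube}
Every $x\in\Lambda^*\setminus\Z v$ satisfies $\|x\|\gg K^{1/2}$, and
\[
\sum_{x\in\Lambda^*\setminus\Z v}I(x)\ll\log2K.
\]
\end{lemma}

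\begin{proof}
Let $\lambda=\lambda_1\le\dots\le\lambda_4$ be the successive minima of $\Lambda^*$ for $\|\cdot\|$. Then $\lambda_4\ll K$, and $\lambda_1\lambda_2\lambda_3\lambda_4\asymp K^3$ by Minkowski's second theorem. Hence $\lambda_2^2\ge\lambda_1\lambda_2\gg K$. This gives the first claim, since vectors outside $\Z v$ have norm at least $\lambda_2$. For $R\ge\lambda_2$ the number of $x\in\Lambda^*$ with $\|x\|\le R$ is
\[
\ll\prod_{i=1}^4\frac{\lambda_i+R}{\lambda_i}\ll\frac{R^2(K+R)^2}{K^3}.
\]
By Lemma \ref{le:integral}, the range $R/2<\|x\|\le R$ contributes $O((1+R/K)^{-1})$. We conclude by summing over dyadic $R$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:weyl}}

Apply Proposition \ref{prop:theta} with $\eta_k=\operatorname{sgn}W_k(\xi)$. Then
\begin{equation}\label{eq:start}
\frac1K\sum_{k\sim K}|W_k(\xi)|\ll(n/K)^{1/2}\,|\langle\Theta_\xi,\CG\rangle|.
\end{equation}
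Let $\mathcal F$ be the union of $N$ consecutive translates of the standard fundamental domain of $\SL$. It lies in a vertical strip of width $N$, in the region $y\ge1/2$, and it contains all points of this strip with $y\ge1$. With $\sigma$ running over $\pm\Gamma\backslash\SL$, we have
\begin{equation}\label{eq:fold}
\langle\Theta_\xi,\CG\rangle=\frac1N\sum_\sigma\int_{\mathcal F}(\Theta_\xi|\sigma)\,\overline{(\CG|\sigma)}\,\frac{\dd u\dd y}{y^2}.
\end{equation}
For a parameter $0<T\le K$, let $\CA=\{x\in\Z v:\|x\|\le T\}$, and write
\[
\Theta_\xi|\sigma=\Theta^\sigma_{\Lambda^*\setminus\CA}+1_{y<1}\Theta^\sigma_\CA+1_{y\ge1}\Theta^\sigma_\CA .
\]
By Lemmas \ref{le:parseval}--\ref{le:tube}, the first two terms have squared norm on $\mathcal F$
\[
\ll\log2K+\sum_{j>T/\lambda}\frac K{(j\lambda)^2}+\frac{\#\CA}K\ll\log2K+\frac K{T\lambda}.
\]
By Cauchy--Schwarz and Proposition \ref{prop:theta}(2), their contribution to \eqref{eq:fold} is
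\begin{equation}\label{eq:long}
\ll n^\eps\big(K+K^{3/2}(T\lambda)^{-1/2}\big).
\end{equation}

In the third term the integral over $u$ runs through a full period. So $x=0$ contributes nothing, and each non-zero $x\in\CA$ is paired only with $g^\sigma_\nu$ for $\nu=|x|^2/2$. Here $\nu\le K^2/2<n$. By Cauchy--Schwarz in $y$, Lemma \ref{le:integral} and Proposition \ref{prop:theta}(3), such an $x$ contributes
\[
\ll I(x)^{1/2}K^{1/2}n^\eps\Big(1+\frac{n^{1/2}\|x\|}{K^2}\Big)^{1/2}\ll n^\eps\Big(\frac K{\|x\|}+\frac{n^{1/4}}{\|x\|^{1/2}}\Big).
\]
Summing over $x=jv$ with $0<|j|\le T/\lambda$ gives
\begin{equation}\label{eq:short}
\ll n^\eps\big(K+n^{1/4}T^{1/2}\lambda^{-1}\big).
\end{equation}
We choose $T=\min(K,K^{3/2}\lambda^{1/2}n^{-1/4})$. Then both \eqref{eq:long} and \eqref{eq:short} are
\[
\ll n^\eps\big(K+K^{3/4}n^{1/8}\lambda^{-3/4}\big),
\]
and the theorem follows from \eqref{eq:start}.\qed

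\subsection{Proof of Theorems \ref{thm:general} and \ref{thm:dioph}}

Since $\lambda\gg1$, Lemma \ref{le:smooth} and Theorem \ref{thm:weyl} give, for $1\le M\le n^{1/3}$,
\[
D_F(n;\xi)\ll n^\eps\big(n/M+n^{1/2}M^{1/2}+n^{5/8}M^{1/4}\big).
\]
Taking $M=n^{3/10}$ proves Theorem \ref{thm:general}.

If \eqref{eq:dioph} holds, then it also holds on $\Lambda^*$ with a smaller constant, because $\Lambda$ has finite index in $\Lambda^*$. Hence $\lambda\gg_c\max(|v|,K|v|^{-5})\ge K^{1/6}$. For $K\le n^{1/3}$ we obtain
\[
\Sigma(K;\xi)\ll_cn^{1/2+\eps}\big(K^{1/2}+(Kn)^{1/8}\big)\ll n^{2/3+\eps}.
\]
Theorem \ref{thm:dioph} follows from Lemma \ref{le:smooth} with $M=n^{1/3}$.\qed

\section{Counting points on the sphere}

From now on $F$ is the sum of four squares. Thus $\Lambda=\sqrt2\,\Z^4$ and $\Lambda^*=2^{-1/2}\Z^4$, and $n$ is odd. We complement Theorem \ref{thm:weyl} by a bound whose second term decreases with $K$.

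\begin{theorem}\label{thm:large}
For $1\le K\le n^{1/3}$ we have
\[
\Sigma(K;\xi)\ll n^{1/2+\eps}\big(K^{1/2}+n^{1/4+\theta/2}K^{-1/2}\big).
\]
\end{theorem}

\subsection{Moving the centre}

Write $v=2^{-1/2}\mathbf m$, so that $\mathbf m\in\Z^4$ is primitive, and put $\ell=|\mathbf m|^2$. Changing the sign of $v$ if necessary, we may assume that $\delta:=\alpha_\xi(v)$ is at most $\pi/2$.

\begin{lemma}\label{le:move}
There is an absolute constant $c_0>0$ with the following property. Let $1\le K\le n^{1/3}$. If $\lambda\ge c_0K^{1/2}$, then
\[
\sum_{k\sim K}|W_k(\xi)|\ll n^{1/2+\eps}K^{3/2}.
\]
If $\lambda<c_0K^{1/2}$, then
\[
\sum_{k\sim K}|W_k(\xi)-W_k(\xi')|\ll n^{1/2+\eps}K^{3/2}
\]
for every unit vector $\xi'$ at angle $\delta$ from a primitive $\mathbf m'\in\Z^4$ with $|\mathbf m'|^2=\ell$.
\end{lemma}

\begin{proof}
In the first case take $T=c_0K^{1/2}/2$ in the proof of Theorem \ref{thm:weyl}. Then $\CA=\{0\}$, so \eqref{eq:short} is absent, while \eqref{eq:long} is $O(Kn^\eps)$.

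In the second case, $v'=2^{-1/2}\mathbf m'$ has length $\lambda$ for the norm attached to $\xi'$. It is primitive, so if $c_0$ is small enough then Lemma \ref{le:tube} shows that it is a shortest vector for that norm.

The number of odd coordinates of $\mathbf m$ lies in $\{1,2,3,4\}$ and is congruent to $\ell$ modulo $4$. The same is true of $\mathbf m'$. Hence $v$ and $v'$ agree modulo $\Lambda$ up to a permutation of the coordinates, and so $\epsilon_\sigma(jv)=\epsilon_\sigma(jv')$ for all $j\in\Z$ and all $\sigma$. Furthermore $|v|=|v'|$, and $\Phi_\xi(tv)=\Phi_{\xi'}(tv')$ for all real $t$.

It follows that in the difference of the expansions \eqref{eq:cusp} for $\xi$ and for $\xi'$, the terms from $\Z v$ cancel those from $\Z v'$ exactly. By Lemmas \ref{le:parseval} and \ref{le:tube}, what remains has squared norm $O(\log2K)$ on $\mathcal F$. Choose $\CG$ according to the signs of $W_k(\xi)-W_k(\xi')$. Then \eqref{eq:fold} and Proposition \ref{prop:theta}(2) give $\langle\Theta_\xi-\Theta_{\xi'},\CG\rangle\ll Kn^\eps$, and the claim follows from Proposition \ref{prop:theta}(1).
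\end{proof}

\subsection{A sum of class numbers}

Identify $\R^4$ with the Hamilton quaternions, so that $a\cdot b=\Re(\bar ab)$. For $m\ge1$ put
\[
V_k(m):=\sum_{\substack{c\in\Z^4\\|c|^2=m}}U_k\Big(\frac{\Re c}{\sqrt m}\Big)=\sum_{t^2\le m}r_3(m-t^2)\,U_k\Big(\frac t{\sqrt m}\Big),
\]
where $r_3$ counts representations as a sum of three squares.

\begin{lemma}\label{le:class}
For $m,K\ge1$, $r\in\R$ and admissible $w$, we have
\[
\frac1K\sum_kw\Big(\frac kK\Big)e^{ikr}V_k(m)\ll K+m^{1/2+\theta/2+\eps}\Big(1+\frac{\sqrt m}K\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Put $\Omega(\alpha)=K^{-1}\sum_kw(k/K)e^{ikr}\sin((k+1)\alpha)$. Summing by parts twice shows that
\[
|\Omega(\alpha)|+K^{-1}|\Omega'(\alpha)|\ll\sum_\pm\big(1+K\operatorname{dist}(r\pm\alpha,2\pi\Z)\big)^{-2}.
\]
Define $\omega(t)=\Omega(\arccos(t/\sqrt m))$ for $|t|\le\sqrt m$, and $\omega(t)=0$ otherwise. This function has total variation $O(1)$. Its integral vanishes, because $\sin((k+1)\alpha)$ is orthogonal to $\sin\alpha$ for $k\ge1$. Consequently
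\begin{equation}\label{eq:omega}
\sum_{t\in\Z}|\omega(t)|\ll1+\frac{\sqrt m}K,\qquad
\sum_{t\in\Z}\omega(t)\e(lt/q)\ll\frac q{1+|l|}\quad(|l|\le q/2).
\end{equation}

Let $g(a,l;q)=\sum_{b\bmod q}\e((ab^2+lb)/q)$, and for $D\ge1$ define
\[
A_q(D):=q^{-3}\sum_{\substack{a\bmod q\\\gcd(a,q)=1}}g(a,0;q)^3\,\e(-aD/q),\qquad Z_D(s):=\sum_{q\ge1}\frac{A_q(D)}{q^s}.
\]
Bateman \cite{Bat} proved that $r_3(D)=2\pi\sqrt D\,Z_D(0)$. The terms with $t^2=m$ contribute $O(K)$, so the sum to be estimated is
\begin{equation}\label{eq:bateman}
2\pi\sqrt m\sum_{t^2<m}\omega(t)Z_{m-t^2}(0)+O(K).
\end{equation}

Let $\chi$ be the primitive character attached to $\mathbb Q(\sqrt{-D})$. The Euler factor of $Z_D$ at $p\nmid2D$ is $1+\chi(p)p^{-1-s}$. For $p\mid2D$ we have $|A_{p^j}(D)|\le2^{3/2}p^{-j/2}$, and $A_{p^j}(D)=0$ for $j>\operatorname{ord}_p(D)+3$. Hence, for $\Re s>-1/2$, the function $Z_D(s)$ equals $L(1+s,\chi)/\zeta(2+2s)$ times a holomorphic function of size $O(D^\eps)$. Shifting the contour in a Mellin integral to $\Re s=-1/2+\eps$ and using \eqref{eq:subconvex}, we obtain for $Q\ge1$
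\begin{equation}\label{eq:afe}
Z_D(0)=\sum_{q\ge1}A_q(D)e^{-q/Q}+O(D^{\theta+\eps}Q^{-1/2+\eps}).
\end{equation}

The function $t\mapsto A_q(m-t^2)$ has period $q$, and its Fourier coefficients are
\[
q^{-4}\sum_{\substack{a\bmod q\\\gcd(a,q)=1}}g(a,0;q)^3g(a,-l;q)\,\e(-am/q)\ll q^{-3/2}\tau(q)\gcd(m,q)^{1/2}.
\]
This is the standard estimate for the complete sums in the four squares problem; see \cite{Est} or \cite[Lemma 1]{BF}. With \eqref{eq:omega} it gives
\[
\sum_t\omega(t)A_q(m-t^2)\ll q^{-1/2+\eps}\gcd(m,q)^{1/2}.
\]
By \eqref{eq:afe}, the sum over $t$ in \eqref{eq:bateman} is therefore
\[
\ll(mQ)^\eps\Big(Q^{1/2}+m^\theta Q^{-1/2}\Big(1+\frac{\sqrt m}K\Big)\Big).
\]
We take $Q=m^\theta(1+\sqrt m/K)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:large}}

By Lemma \ref{le:move} we may assume that $\lambda<c_0K^{1/2}$, so that $\ell\ll K$. By the same lemma, we may replace $W_k(\xi)$ in the definition of $\Sigma(K;\xi)$ by its average $\overline W_k$ over all $\mathbf m'$ and $\xi'$, at a cost of $O(n^{1/2+\eps}K^{1/2})$. Let $r^*(\ell)$ be the number of the $\mathbf m'$. It is non-zero, so Jacobi's formula gives $r^*(\ell)\gg\ell$. By the mean value property of zonal harmonics,
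\[
\overline W_k=\frac{U_k(\cos\delta)}{k+1}\cdot\frac1{r^*(\ell)}\sum_{\mathbf m'}\sum_{\substack{b\in\Z^4\\|b|^2=n}}U_k\Big(\frac{\mathbf m'\cdot b}{\sqrt{\ell n}}\Big).
\]

For odd $n$ and any $m\ge1$ we have the Hecke relation
\[
\sum_{|a|^2=m}\ \sum_{|b|^2=n}U_k\Big(\frac{\Re(\bar ab)}{\sqrt{mn}}\Big)=8\sum_{d\mid\gcd(m,n)}d\,V_k(mn/d^2).
\]
Indeed, the order $\Z^4$ has eight units, its left ideals of odd norm are principal, and it is isomorphic to $M_2(\Z_p)$ at each odd $p$. So an element $c$ of norm $mn$ has exactly $8\sum d$ right divisors of norm $n$, where $d$ runs over the positive integers dividing $m$, $n$ and $c$.

Removing the primitivity of $\mathbf m'$ by M\"obius inversion, we arrive at
\[
\overline W_k=\frac{U_k(\cos\delta)}{k+1}\cdot\frac8{r^*(\ell)}\sum_{f^2\mid\ell}\mu(f)\sum_{d\mid\gcd(\ell/f^2,n)}d\,V_k\Big(\frac{\ell n}{f^2d^2}\Big).
\]
The first factor equals $1$ if $\delta=0$, and $(2\sin\delta)^{-1}\int_{-\delta}^\delta e^{i(k+1)s}\dd s$ otherwise. As $\delta\le\pi/2$, it only produces a bounded average over shifts of $r$. We can therefore apply Lemma \ref{le:class} to each term. Using $d\le\ell$, $K\le\sqrt n$ and $\theta\le1/4$, we get
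\begin{align*}
\frac1K\sum_kw\Big(\frac kK\Big)e^{ikr}\overline W_k
&\ll\frac{n^\eps}\ell\Big(\ell K+(\ell n)^{3/4+\theta/2}K^{-1/2}\Big)\\
&\ll n^\eps\big(K+n^{3/4+\theta/2}K^{-1/2}\big).
\end{align*}
Since $K\le(nK)^{1/2}$, this proves the theorem.\qed

\subsection{Proof of Theorem \ref{thm:squares}}

Let $1\le K\le n^{1/3}$. We combine Theorems \ref{thm:weyl} and \ref{thm:large} by means of the inequality
\[
\min\big(K^{1/4}n^{1/8},\,n^{1/4+\theta/2}K^{-1/2}\big)\le\big(K^{1/4}n^{1/8}\big)^{2/3}\big(n^{1/4+\theta/2}K^{-1/2}\big)^{1/3}=n^{1/6+\theta/6}.
\]
As $K^{1/2}\le n^{1/6}$, this gives $\Sigma(K;\xi)\ll n^{2/3+\theta/6+\eps}$. The theorem now follows from Lemma \ref{le:smooth} with $M=n^{1/3}$.\qed

\end{document}
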